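\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\renewcommand{\proofname}{\upshape\bfseries Proof}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cW}{\mathcal W}
\newcommand{\bv}{\mathbf v}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\LARGE Yang-Baxter $R$-operators\\[2mm]
and weak antilocalization in two dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We study a two-dimensional network model of the symmetry class DIII with
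independent, identically distributed scattering matrices. The disorder is
chosen so that its Fourier transform is given by the orthosymplectic
$\hat{\cal R}$-operator, a ratio of Euler Gamma-functions. We calculate all
Lyapunov exponents on a cylinder of arbitrary circumference $n$ in terms of
the norms of orthogonal polynomials. We then prove that, in the isotropic
case, the $r$-th smallest positive exponent is asymptotic to
$\pi r/(n\log n)$. Thus the model is a two-dimensional metal in the sense of
finite-size scaling, and it obeys the logarithmic law of weak
antilocalization.
\end{abstract}

\section{Introduction}

Two is the marginal dimension in the scaling theory of Anderson localization
\cite{AALR}, and the fate of a planar disordered conductor depends on its
symmetry. In the presence of spin-orbit scattering the conductivity is
predicted to grow as the logarithm of the size of the sample \cite{HLN}. This
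effect is called weak antilocalization. The same prediction was made for
superconductors without spin rotation symmetry, in particular for the class
DIII \cite{SF} (see the review \cite{EM}). It has been tested numerically on
network models \cite{Ful}. These networks also describe random non-unitary
circuits of Majorana fermions \cite{JBKL}, \cite{Fava}.

The standard way to identify the phase \cite{MK}, \cite{PS} is to put the
system on a cylinder of circumference $n$ and to follow the small positive
Lyapunov exponents $\gamma$ of the transfer matrix. The product $n\gamma$
tends to infinity in an insulator, to a positive constant at a critical point,
and to zero in a metal. Weak antilocalization means that $n\gamma$ is of order
$1/\log n$.

To our knowledge, metallic behaviour in this sense has not been proved for any
two-dimensional model with independent short-range disorder. The known results
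are of a different kind. Delocalization near the Landau levels \cite{GKS}
follows from a topological argument, which does not distinguish a metal from a
critical point. For the Chalker-Coddington network \cite{CC} on a cylinder the
mean of the positive exponents is known \cite{ABJ}. Complete Lyapunov spectra
have been calculated for rotation invariant ensembles \cite{New}, and at weak
disorder and fixed width under a random phase hypothesis \cite{LSS}. In the
last two cases all channels are mixed at every step, so that the second
dimension is lost.

Our starting point is a result on the Yang-Baxter equation. Isaev, Karakhanyan
and Kirschner \cite{IKK}, extending \cite{FTT} and \cite{KaKi}, showed that the
$osp(N|M)$ invariant $\hat{\cal R}$-operator for two super-oscillators is a
function of one invariant $z$, the generator of the rotation which mixes the
two oscillators. By passing to the eigenvectors $c_\pm$ of this rotation they
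reduced the $RLL$ relation to a scalar difference equation and solved it:
\begin{equation}\label{ftt}
(z-u)\,\hat{\cal R}(u|z+1)=(z+u)\,\hat{\cal R}(u|z-1),\qquad
\hat{\cal R}(u|z)=\frac{\Gamma\big(\frac12(z+1+u)\big)}
{\Gamma\big(\frac12(z+1-u)\big)} .
\end{equation}
A function of $z$ is an average of rotations. Since (\ref{ftt}) does not
contain $N$ and $M$, the weight of this average is the same for all numbers of
fermionic and bosonic replicas. It can therefore serve as a distribution of
quenched disorder.

In the present paper we apply this observation to rotations by complex angles,
which are the nodes of a DIII network. The spectral parameter $0<u<1$ becomes
the anisotropy, and $u=\frac12$ is the isotropic point. We find the exponents
$\gamma_1\ge\dots\ge\gamma_n=0$ for every $n$. The main result is that for
every fixed $r\ge1$
\begin{equation}\label{main}
\gamma_{n-r}=\frac{\pi r\,\tan(\pi u/2)}{n\log n}\,\big(1+o(1)\big),
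\qquad n\to\infty .
\end{equation}
The disorder is of fixed strength, and the proof uses no replica limit. The
result concerns this family of distributions at the particle-hole symmetric
energy. We make no statement about the spectral type of the network on the
infinite plane.

Several ingredients have predecessors. An $R$-operator was written as an
integral over rotations in \cite{BHLY}, and products of holomorphic and
antiholomorphic $R$-operators occur in $SL(2,\C)$ spin chains \cite{DKM}.
Disorder adapted to an integrable local move is used for dimers in \cite{DVP}.
The idea of constructing a stationary measure from hidden variables and a
local exchange relation is taken from the theory of polymers on a strip
\cite{BCY}. The shift of the contour in Section 5 is a variant of the method
of \cite{DZ}, and the Appendix follows the treatment of strongly tempered
spaces in \cite[\S6.2]{SV}.

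We proceed in the following order. In Section 2 we define the model. In
Section 3 we construct stationary measures and express the Lyapunov exponents
through their total masses. In Section 4 we calculate these masses in terms of
orthogonal polynomials. In Section 5 we obtain a second form for the norms of
the polynomials, from which (\ref{main}) is deduced in Section 6. The Appendix
contains the proof of a Parseval formula needed in Section 4.

\section{The network model and the distribution of disorder}

Let $n\ge2$ and let $x_j$, $j\in\Z/2n\Z$, be the coordinates in $\C^{2n}$. For
$\theta\in\C/2\pi\Z$ we denote by $\Omega_j(\theta)$ the rotation
\begin{equation}\label{gate}
(x_j,\,x_{j+1})\ \mapsto\
(x_j\cos\theta+x_{j+1}\sin\theta,\ -x_j\sin\theta+x_{j+1}\cos\theta).
\end{equation}
The transfer matrix of one period of the network is
\begin{equation}
M=\prod_{j\ \rm odd}\Omega_j(\theta_j)\prod_{j\ \rm even}\Omega_j(\theta_j)
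\ \in\ SO(2n,\C).
\end{equation}
The rotations are the nodes of a square lattice drawn diagonally on a
cylinder. If one period has length $1$, the circumference is $n$. The numbers
$\re x_j$ and $\im x_j$ are the amplitudes of two Majorana modes which run
along a link in opposite directions. The current $\re\sum x_j^2$ is conserved.
The map $x\mapsto ix$ commutes with $M$, reverses the current and has square
$-1$. It is the time reversal of the class DIII.

To choose the distribution of $\theta$, substitute
$\hat{\cal R}(-u|z)=\int\rho(\theta)e^{i\theta z}d\theta$ in (\ref{ftt}). The
difference equation turns into $(\rho\sin\theta)'=u\rho\cos\theta$, so that
$\rho=\sin^{u-1}\theta$. We multiply this solution by its complex conjugate.
Thus {\em all angles are independent and have the distribution}
\begin{equation}\label{law}
{\rm const}\cdot|\sin\theta|^{2u-2}\,d^2\theta ,\qquad 0<u<1 .
\end{equation}
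The variable $y=e^{2i\theta}$ then has the density
${\rm const}\cdot|y|^{-1-u}|1-y|^{2u-2}$.

The unitary characters of $\C^*$ are
\[
\chi_v(y)=(y/|y|)^m|y|^{it},\qquad v=m+it\in\Sigma:=\Z+i\R ,
\]
and we write $\int_\Sigma dv=\sum_m\int dt$. The complex Beta integral (see,
e.g., \cite{DKM}) states that for $a,b>0$, $a+b<1$
\begin{equation}\label{beta}
\int_\C|y|^{2a-2}|1-y|^{2b-2}\chi_v(y)\,d^2y
=\pi\,\frac{\Gamma(b)\,\Gamma(a+\frac v2)\,\Gamma(1-a-b+\frac{\bar v}2)}
{\Gamma(1-b)\,\Gamma(a+b+\frac v2)\,\Gamma(1-a+\frac{\bar v}2)} .
\end{equation}
Hence (\ref{law}) is normalizable, and its Fourier transform is
\[
\E\,\chi_v(e^{2i\theta})
=\big|\hat{\cal R}(-u|v)/\hat{\cal R}(-u|0)\big|^2 .
\]

Let $M_1,M_2,\dots$ be independent copies of $M$ and $M^{(m)}=M_m\cdots M_1$.
Since $\im\theta$ has exponential tails, $\E\log\|M^{\pm1}\|<\infty$. The
Lyapunov exponents are defined by the almost sure limits
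\begin{equation}\label{lyap}
\gamma_1+\dots+\gamma_k=\lim_{m\to\infty}\frac1m\log\|\Lambda^kM^{(m)}\| .
\end{equation}
They are non-random, and $\gamma_{2n+1-k}=-\gamma_k$. By the Oseledets theorem
\cite{Os}, almost surely every vector outside a proper random subspace of
$\Lambda^k\C^{2n}$ grows at the rate (\ref{lyap}).

\begin{proposition}
We have $\gamma_n=0$.
\end{proposition}

\begin{proof}
Let $s_1\ge\dots\ge s_{n-1}\ge|s_n|$ be the radial coordinates of $M^{(m)}$ in
the Cartan decomposition of $SO(2n,\C)$. The norms of $M^{(m)}$ on self-dual
and anti-self-dual $n$-vectors are $\exp(s_1+\dots+s_{n-1}\pm s_n)$, and both
have non-random growth rates. The reflection $x_1\mapsto-x_1$ exchanges these
two spaces. Conjugation by it changes the signs of some angles and preserves
their distribution. So the two rates coincide and $s_n/m\to0$.
\end{proof}

This zero is forced by symmetry and does not indicate a metal. The phase is
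determined by $\gamma_{n-1},\gamma_{n-2},\dots$

\begin{remark}
Put $\theta=\alpha+i\beta$. Up to signs, the amplitudes for the two turns and
for going straight at a node form the unit vector
\[
(a_1,a_2,a_3)=\Big(\frac{\cos\alpha}{\cosh\beta},\ \tanh\beta,\
\frac{\sin\alpha}{\cosh\beta}\Big).
\]
On the unit sphere (\ref{law}) has the density
${\rm const}\cdot(1-a_1^2)^{u-1}(1-a_2^2)^{-u}$. A rotation of the lattice by
a right angle thus replaces $u$ by $1-u$.
\end{remark}

\section{The exchange relation and the stationary measures}

Fix $1\le k\le n-1$. Let $\cS$ be the set of invertible complex symmetric
$k\times k$ matrices. The group $G=GL(k,\C)$ acts on it by $P\mapsto gPg^T$.

\begin{proposition}\label{exch}
Let $P\in\cS$ and $x,x'\in\C^k$. Put
\[
x(\theta)=x\cos\theta+x'\sin\theta,\quad
P(\theta)=P+x(\theta)x(\theta)^T,\quad
\widetilde P=P+xx^T+x'x'^T ,
\]
and $x_\pm=\frac12(x\mp ix')$. If $P(0),\widetilde P\in\cS$ and
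$x_+^TP^{-1}x_+\ne0$, then
\begin{equation}\label{exchange}
\E\,|\det P(\theta)|^{-1-u}
=|\det P(0)|^{-1+u}\;|\det P\,\det\widetilde P|^{-u} .
\end{equation}
\end{proposition}

\begin{proof}
The vectors $x_\pm$ play the role of the $c_\pm$ of \cite{IKK}. We have
\[
x(\theta)=e^{i\theta}x_++e^{-i\theta}x_-,\qquad
\widetilde P=P+2(x_+x_-^T+x_-x_+^T).
\]
Write $(a,b)=a^TP^{-1}b$ and $y=e^{2i\theta}$. Then
\begin{align*}
\det P(\theta)/\det P&=(x_+,x_+)\,y+1+2(x_+,x_-)+(x_-,x_-)\,y^{-1},\\
\det\widetilde P/\det P&=\big(1+2(x_+,x_-)\big)^2-4(x_+,x_+)(x_-,x_-).
\end{align*}
The second expression is the discriminant of the first. Therefore
\[
\det P(\theta)=A\,\frac{(y-y_1)(y-y_2)}{y},\qquad
A^2(y_1-y_2)^2=\det P\det\widetilde P .
\]
In the expectation the powers of $|y|$ cancel, and we are left with
\[
\frac{|A|^{-1-u}\int|y-y_1|^{-1-u}|y-y_2|^{-1-u}|1-y|^{2u-2}\,d^2y}
{\int|y|^{-1-u}|1-y|^{2u-2}\,d^2y}.
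\]
The exponents in the upper integral add up to $-4$. The M\"obius map
$(y_1,1,y_2)\mapsto(0,1,\infty)$ transforms it into the lower integral times
$|(1-y_1)(1-y_2)|^{u-1}|y_1-y_2|^{-2u}$. This gives (\ref{exchange}).
\end{proof}

By a {\em closed chain} we mean a collection $P_j\in\cS$, $x_j\in\C^k$,
$j\in\Z/2n\Z$, such that
\begin{equation}
P_j=P_{j-1}+x_jx_j^T
\end{equation}
and the matrix $X=(x_1,\dots,x_{2n})$ has rank $k$. Summation over $j$ gives
$XX^T=0$, so the rows of $X$ span an isotropic $k$-plane in $\C^{2n}$. The map
$X\mapsto XX^T$ is a submersion on matrices of rank $k$. Hence
$dP_0\,dX\,\delta(XX^T)$ is a smooth measure on closed chains, and it is
unchanged if $dP_0$ is replaced by any $dP_j$.

The rotation $\Omega_j(\theta)$ acts on almost all chains. It transforms
$x_j,x_{j+1}$ by (\ref{gate}) and leaves all $P_i$ with $i\ne j$ fixed. It
preserves the above measure and commutes with the free and proper action
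$(P_j,x_j)\mapsto(gP_jg^T,gx_j)$ of $G$. Put
\[
D=\prod_{j\ \rm odd}|\det P_j|,\qquad
\Theta=D\Big/\prod_{j\ \rm even}|\det P_j| ,
\]
and consider for $-1<u<1$ the measure
\begin{equation}\label{nu}
\Theta^u\prod_{j=1}^{2n}|\det P_j|^{-1}\;dP_0\,dX\,\delta(XX^T).
\end{equation}
It is $G$-invariant, because the Jacobian of $dP_0$ cancels that of the
delta-function, and the factor $|\det g|^{4n}$ from $dX$ cancels against the
product. Let $\nu_u$ be its quotient by $G$ and let $Z_k(u)$ be the total mass
of $\nu_u$. Here and below, the integral of an invariant function over a
quotient is its integral against any weight $\alpha\ge0$ which satisfies
$\int_G\alpha(g\,\cdot)\,dg=1$. In Section 4 we show, independently of the
next statement, that $Z_k(u)<\infty$ for $|u|<1$.

\begin{proposition}\label{sum}
For $0<u<1$ and $1\le k\le n-1$,
\begin{equation}
\gamma_1+\dots+\gamma_k=\frac1n\,\partial_u\log Z_k(u).
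\end{equation}
\end{proposition}

\begin{proof}
The distribution (\ref{law}) is even, and the assumptions of Proposition
\ref{exch} hold for almost every chain. Hence a random rotation $\Omega_j$
raises the exponent of $|\det P_j|$ in the density from $-1-u$ to $-1+u$ and
lowers the exponents of its two neighbours by $u$. It follows that the even
layer of $M$ takes $\nu_u$ to $\nu_{-u}$, and the odd layer takes $\nu_{-u}$
back to $\nu_u$. In particular, $Z_k$ is even and $\nu_u/Z_k(u)$ is
stationary.

Take a chain whose class has this distribution, independently of the disorder,
and apply $M_1,M_2,\dots$ to it. The quantity $\log D$ changes only in the odd
layers, where its increment equals that of $\log\Theta$. Since
$Z_k(u)=\int\Theta^ud\nu_0$ is finite on an open interval, $\log\Theta$ is
integrable. Its mean is $-\partial_u\log Z_k$ before an odd layer and
$\partial_u\log Z_k$ after it. So the increments of $\log D$ per period are
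identically distributed, with mean $2\partial_u\log Z_k$, and their averages
are uniformly integrable.

Let $\omega\in\Lambda^k\C^{2n}$ be the exterior product of the rows of $X$. The
ratio $D/\|\omega\|^{2n}$ is $G$-invariant, so its distribution is the same
after every period. Therefore the average increment of $\log D$ over $m$
periods differs from $\frac{2n}m\log(\|\Lambda^kM^{(m)}\omega\|/\|\omega\|)$ by
a term which tends to zero in probability.

For $k<n$ the variety of isotropic $k$-planes is irreducible, and the
corresponding vectors $\omega$ span the irreducible module $\Lambda^k\C^{2n}$.
Our plane has an absolutely continuous distribution on this variety, so
$\omega$ almost surely avoids the exceptional subspace of the Oseledets
theorem. Thus the average increment tends in probability to
$2n(\gamma_1+\dots+\gamma_k)$. By uniform integrability this limit equals its
mean.
\end{proof}

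\section{The Lyapunov spectrum in terms of orthogonal polynomials}

Introduce the function
\begin{equation}
\kappa(v)=\frac12\,
\frac{\Gamma\big(\frac14(2v+1+u)\big)\,\Gamma\big(\frac14(2v+1-u)\big)}
{\Gamma\big(\frac14(2v+3+u)\big)\,\Gamma\big(\frac14(2v+3-u)\big)} .
\end{equation}
It has no zeros or poles in the half-plane $\re v\ge0$, where
$\kappa(v)\sim1/v$ at infinity. The reflection formula for the Gamma-function
gives
\begin{equation}\label{refl}
-\frac{\kappa(v)}{\kappa(-v)}=\frac{\sin\pi v-c}{\sin\pi v+c},\qquad
c=\cos\frac{\pi u}2 .
\end{equation}
In particular, $|\kappa|$ is even on $\Sigma$. Let $\cal H$ be the space of
polynomials of degree at most $n-2$ with the scalar product
\begin{equation}\label{scal}
\langle p_1,p_2\rangle
=\int_\Sigma p_1(v)\,\overline{p_2(v)}\;|\kappa(v)|^{2n}\,dv .
\end{equation}
We denote by $h_j(u)$ the squared norm of the monic orthogonal polynomial of
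degree $j$.

We need some harmonic analysis on $\cS$. The invariant measure is
$d^*P=|\det P|^{-k-1}dP$. Let $d_a(P)$ be the ratio of the leading principal
minors of $P$ of orders $a$ and $a-1$, and put
\begin{equation}
e_\bv(P)=\prod_{a=1}^k|d_a|^{\,a-\frac{k+1}2}\,\chi_{v_a}(d_a),\qquad
\bv=(v_1,\dots,v_k)\in\Sigma^k .
\end{equation}
For a lower triangular $\beta\in G$ we have
$e_\bv(\beta P\beta^T)=e_\bv(\beta\beta^T)e_\bv(P)$, and almost every $P$ has
the form $\beta\beta^T$. Call a $G$-invariant kernel $\Phi(P,P')$
{\em admissible} if $\int|\Phi(1,P)|e_0(P)d^*P<\infty$. For such a kernel we
obtain, for almost every $P$,
\begin{equation}\label{eig}
\int\Phi(P,P')e_\bv(P')d^*P'=\widehat\Phi(\bv)\,e_\bv(P),\qquad
\widehat\Phi(\bv)=\int\Phi(1,P)e_\bv(P)d^*P .
\end{equation}
Let $\cX\subset\cS\times\cS$ consist of the pairs for which $P^{-1}P'$ has
simple spectrum. It has full measure. Simultaneous diagonalization shows that
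$G$ acts on $\cX$ properly, with finite stabilizers. Write
$\Delta(\bv)=\prod_{a<b}(v_a-v_b)$.

\begin{proposition}\label{pars}
If $\Phi$ is admissible and $\widehat\Phi\Delta\in L^2(\Sigma^k)$, then
\[
\int_{\cX/G}|\Phi|^2\,d^*P\,d^*P'
=C\int_{\Sigma^k}|\widehat\Phi(\bv)\Delta(\bv)|^2\,d\bv ,
\]
where $C>0$ depends only on $k$ and the normalization of the Haar measure.
\end{proposition}

The proof is given in the Appendix. Now we can calculate the spectrum.

\begin{proposition}\label{spec}
For $1\le k\le n-1$ and $|u|<1$ we have $Z_k(u)=C\,h_0(u)\cdots h_{k-1}(u)$,
where $C$ does not depend on $u$. Consequently, for $0<u<1$,
\begin{equation}\label{exact}
\gamma_k=\frac1n\,\partial_u\log h_{k-1}(u) .
\end{equation}
\end{proposition}

\begin{proof}
For $|\xi|<\frac12$ define a $G$-invariant operator by
\begin{equation}\label{Qop}
(Q_\xi\varphi)(P)=|\det P|^{\frac k2-\xi}\int_{\C^k}
|\det(P+xx^T)|^{\xi-\frac k2-1}\,\varphi(P+xx^T)\,dx .
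\end{equation}
As in (\ref{eig}), its eigenvalue on $e_\bv$ can be calculated at $P=1$. The
leading minors of $1+xx^T$ are $S_a=1+x_1^2+\dots+x_a^2$, where $x_a$ are now
the components of $x$. Substitute $x_a=S_{a-1}^{1/2}y_a$. Then $d_a=1+y_a^2$
and $dx=\prod_a|d_a|^{k-a}dy$. The eigenvalue becomes the product over $a$ of
\begin{equation}\label{oned}
\int|1+y^2|^{\xi-\frac32}\chi_{v_a}(1+y^2)\,d^2y
=\frac12\int|s|^{\xi-\frac32}|1-s|^{-1}\chi_{v_a}(s)\,d^2s .
\end{equation}
This integral converges absolutely. By (\ref{beta}), for $\xi=\pm u/2$ its
modulus is $\pi|\kappa(v_a)|$.

Let $\xi_j=(-1)^{j-1}u/2$. Since $n\ge k$, the operator
$Q_{\xi_1}\cdots Q_{\xi_n}$ has a kernel with respect to $d^*P$, namely
\[
K(P_0,P_n)=|\det P_0\det P_n|^{\frac{k+1}2}\int\prod_{j=1}^n
\frac{|\det P_j|^{\xi_j-\frac12}\,dx_j}{|\det P_{j-1}|^{\xi_j+\frac12}}\;
\delta\Big(P_n-P_0-\sum_{j=1}^nx_jx_j^T\Big),
\]
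where $P_j=P_{j-1}+x_jx_j^T$. This kernel is non-negative. By (\ref{oned}) it
is admissible and $|\widehat K(\bv)|=\prod_a|\pi\kappa(v_a)|^n$.

Cut a closed chain at $P_0$ and $P_n$. The substitution
$x'_j=ix_{2n+1-j}$, $P'_j=P_{2n-j}$ brings the second half to the same form as
the first. Comparing the exponents, we see that the image of (\ref{nu}) on the
pairs $(P_0,P_n)$ is $K^2\,d^*P_0\,d^*P_n$. Proposition \ref{pars} gives
\[
Z_k(u)={\rm const}\int_{\Sigma^k}|\Delta(\bv)|^2\prod_a|\kappa(v_a)|^{2n}d\bv .
\]
The integral converges because $k-1\le n-2$. Writing $\Delta$ as the
determinant of the monic orthogonal polynomials, we find that it equals
$k!\,h_0\cdots h_{k-1}$. Now (\ref{exact}) follows from Proposition \ref{sum}.
\end{proof}

\begin{remark}
In the simplest case $n=2$ we get
$\gamma_1=\frac12\partial_u\log\int_\Sigma|\kappa|^4dv$. For $u\to1$ the
integral is dominated by the pole at $v=(u-1)/2$ and
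$\gamma_1\sim\frac3{2(1-u)}$. This agrees with the value
$2\,\E|\im(\theta_1+\theta_3)|$ expected at strong disorder from the splitting
$so(4)=sl(2)\oplus sl(2)$.
\end{remark}

\section{The second form of the norms}

The small exponents correspond to the last polynomials in $\cal H$. In this
section we express their norms through a variational problem on the real line,
in which $n$ enters only as a parameter.

By Stirling's formula, $\kappa$ has an asymptotic expansion in powers of $1/v$,
uniform in $\re v\ge0$. It contains only odd powers, since (\ref{refl}) tends
to $1$ exponentially along the imaginary axis. For a polynomial $q$ and
$p\in\cal H$, let $\lambda_q(p)$ be the coefficient of $v^{-1}$ in the
expansion of $qp\kappa^n$. Note that $\lambda_q=0$ for constant $q$. The joint
kernel of $\lambda_v,\dots,\lambda_{v^{r-1}}$ consists of the polynomials of
degree at most $n-1-r$. On this kernel $\lambda_{v^r}$ is the coefficient of
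$v^{n-1-r}$, which has the squared norm $1/h_{n-1-r}$. Hence
\begin{equation}\label{gram}
\frac1{h_{n-1-r}}=\frac{\det{\sf G}_r}{\det{\sf G}_{r-1}},\qquad
{\sf G}_r=\big(\langle\lambda_{v^i},\lambda_{v^j}\rangle\big)_{i,j=1}^r ,
\end{equation}
with the scalar product dual to (\ref{scal}) and $\det{\sf G}_0=1$. The entries
with odd $i+j$ vanish, because even and odd polynomials are orthogonal.

Define
\begin{equation}
\cB(v)=\Big(\frac{\sin\pi v-c}{\sin\pi v+c}\Big)^n,\quad
b(t)=\cB(\tfrac12+it)=\Big(\frac{\cosh\pi t-c}{\cosh\pi t+c}\Big)^n,\quad
w=\frac b{1-b}.
\end{equation}
The function $w$ is positive and even, and it grows like $e^{\pi|t|}$. For
functions $\sigma$ on $\R$, with $\hat\sigma(\eta)=\int\sigma e^{it\eta}dt$, we
introduce two Hilbert norms
\begin{equation}
\|\sigma\|_\pm^2=\int w|\sigma|^2dt
+\frac1{2\pi}\int\frac{|\hat\sigma(\eta)|^2}{1\mp e^{-|\eta|}}\,d\eta .
\end{equation}
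The norm $\|\cdot\|_-$ is finite on $L^2((1+w)dt)$, and $\|\cdot\|_+$ is finite
on its subspace $\int\sigma=0$. The dual Hermitian forms on polynomials are
\begin{equation}\label{dual}
\cQ_\pm(q)=\sup_\sigma\frac{|\int\sigma\bar q\,dt|^2}{\|\sigma\|_\pm^2}
=\max_\sigma\Big(2\re\int\sigma\bar q\,dt-\|\sigma\|_\pm^2\Big).
\end{equation}
Let $\Pi$ be the convolution with $\frac1{\pi(1+t^2)}$, that is, the multiplier
$e^{-|\eta|}$. The unique maximizer in (\ref{dual}) satisfies
$\int\sigma\bar q=\|\sigma\|_\pm^2=\cQ_\pm(q)$ and
\begin{equation}\label{EL}
w\sigma+\phi=q-c_0,\qquad \sigma=(1\mp\Pi)\phi,\qquad \phi\in L^2(\R).
\end{equation}
For the upper sign the constant $c_0$ is the Lagrange multiplier of the
condition $\int\sigma=0$, and $\phi\in L^2$ because $\hat\sigma$ is smooth and
vanishes at $0$. For the lower sign $c_0=0$.

\begin{proposition}\label{second}
Let $q$ be a real polynomial with $q(-v)=\epsilon q(v)$, $\epsilon=\pm1$, and
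put $q_\pm(t)=\frac12\big(q(it+\frac12)\pm q(it-\frac12)\big)$. Then
\begin{equation}
2\pi^2\,\|\lambda_q\|^2=\cQ_+(q_+)-\cQ_-(q_-).
\end{equation}
\end{proposition}

\begin{proof}
We construct the element of $\cal H$ which represents $\lambda_q$. Let
$\sigma_\pm,\phi_\pm$ solve (\ref{EL}) for $q_\pm$. By uniqueness they inherit
the symmetries
\begin{equation}\label{sym}
q_\pm(-t)=\overline{q_\pm(t)}=\pm\epsilon\,q_\pm(t).
\end{equation}
So $c_0$ is real, and it vanishes if $q$ is odd. Replacing $q$ by $q-c_0$ does
not change $\lambda_q$, $q_-$ or $\cQ_+(q_+)$, and we may assume $c_0=0$.
Multiplying (\ref{EL}) by $1-b$, we get
\begin{equation}\label{inteq}
\phi_\pm-q_\pm=b\,(\pm\Pi\phi_\pm-q_\pm).
\end{equation}

Put $\phi=\phi_++\phi_-$ and consider the Cauchy integral
\[
{\cal C}_\phi(v)=\frac1{2\pi}\int\frac{\phi(t)\,dt}{v-\frac12-it}.
\]
Let $F={\cal C}_\phi$ for $\re v>\frac12$ and $A=q+{\cal C}_\phi$ for
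$\re v<\frac12$. Both functions are real on the real axis. On the line
$v=\frac12+it$ we have
\[
F(v)-A(v)=\phi-q_+-q_-,\qquad
F(2-v)-A(-v)=(\Pi\phi)(-t)-\epsilon(q_++q_-).
\]
By (\ref{sym}) and (\ref{inteq}) it follows that on this line
\begin{equation}\label{glue}
F(v)=A(v)+\epsilon\,\cB(v)\,\big(F(2-v)-A(-v)\big).
\end{equation}
For small $\delta>0$ the function $\cB$ is bounded in the strip
$-\delta\le\re v\le\frac12$. The polynomial terms in (\ref{glue}) combine to
$(1-\cB)q$, which decays exponentially. So the right-hand side belongs to the
Hardy space $H^2$ of the strip, and it continues $F$ to an $H^2$ function in
$\re v>-\delta$.

Put $f(v)=F(v)-F(v+2)$. On the imaginary axis we combine (\ref{glue}) at $v$
and at $-v$, using $\cB(-v)=\cB(v)^{-1}$. The function $A$ drops out:
\begin{equation}\label{jump}
f(v)=-\epsilon\,\cB(v)\,f(-v).
\end{equation}
By (\ref{refl}) this means that $p=f/\kappa^n$ satisfies
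$p(-v)=(-1)^{n-1}\epsilon\,p(v)$ on the axis. Hence $p$ extends to an entire
function of polynomial growth and is a real polynomial. The series
$\sum_{j\ge0}f(v+2j)$ converges to $F(v)$, which forces $\deg p\le n-2$.

Let $p_1\in\cal H$ be real, of the same parity as $p$, and put
$g=p_1\kappa^n$. The lines $\re v=\pm m$ contribute equally to
$\langle p_1,p\rangle$. On the line $\re v=m\ge0$ the integrand is
$g(v)f(2m-v)$, and we can move this line to the imaginary axis. Summation over
$m$ gives
\[
\langle p_1,p\rangle=\int g(v)\big(F(-v)+F(2-v)\big)\,dt,\qquad v=it .
\]
The function $g$ also satisfies (\ref{jump}). Together with (\ref{glue}) at
$-v$ this shows that the integrand equals
\[
g(v)A(-v)+g(-v)A(v)+\big[g(v)F(2-v)-g(-v)F(2+v)\big].
\]
We integrate over symmetric intervals. The bracket is odd and drops out, and
the first two terms give equal contributions. In the right half-plane
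$g(v)A(-v)$ is holomorphic and equals an odd polynomial plus
$\epsilon\lambda_q(p_1)/v+O(v^{-2})$. Replacing the interval by a large
semicircle, we obtain
\[
\langle p_1,p\rangle=2\pi\epsilon\,\lambda_q(p_1).
\]
For $p_1$ of the opposite parity both sides vanish. Therefore
$\|\lambda_q\|^2=\epsilon\lambda_q(p)/2\pi$.

It remains to find $\lambda_q(p)$. For $\re v>\frac12$ we have
${\cal C}_{\Pi\phi}(v)={\cal C}_\phi(v+1)$, and so
\[
f(v)=\sum_\pm\big({\cal C}_{\sigma_\pm}(v)\pm{\cal C}_{\sigma_\pm}(v+1)\big).
\]
All moments of $\sigma_\pm$ are finite. Expanding at $v\to+\infty$ and using
(\ref{sym}), we get
\[
\lambda_q(p)=\frac1\pi\sum_\pm\int\sigma_\pm q_\pm\,dt
=\frac\epsilon\pi\big(\cQ_+(q_+)-\cQ_-(q_-)\big). \qedhere
\]
\end{proof}

\section{The limit of wide cylinders}

Fix $0<u<1$ and put
\[
\ell=\frac1\pi\log n,\qquad \tau=\tan\frac{\pi u}2 .
\]
Constants below may depend on $u$ and on a fixed $0<\delta<1$, but not on $n$.
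Write $w=1/(e^J-1)$ with $J=-\log b$. Both $J$ and $-\partial_uJ$ are
comparable to $e^{\pi(\ell-|t|)}$, uniformly in $t$. Hence $\partial_uw>0$ and
\begin{equation}\label{wall}
\begin{aligned}
w+\partial_uw&\le C\exp(-n^\delta/C)&&\text{for }|t|\le(1-\delta)\ell,\\
w\asymp\partial_uw&\asymp e^{\pi(|t|-\ell)}&&\text{for }|t|\ge\ell .
\end{aligned}
\end{equation}
So $w$ acts as a wall which confines $\sigma$ to $[-\ell,\ell]$. This is the
origin of the logarithm in (\ref{main}). Since $w$ depends on $t$ and $u$ only
through $c^{-1}\cosh\pi t$, we also have
\begin{equation}\label{transp}
t\tanh(\pi t)\,\partial_uw=\frac\tau2\,t\,w'(t).
\end{equation}

Introduce
\[
\cI(\sigma)=\frac1{2\pi}\int\frac{|\hat\sigma|^2}{|\eta|}\,d\eta,\qquad
\cW(\sigma)=\int(1+w)|\sigma|^2dt .
\]
The form $\cI$ is invariant under $\sigma(t)\mapsto s^{-1}\sigma(t/s)$. For
$\eta>0$ the functions $(1-e^{-\eta})^{-1}-\eta^{-1}$ and
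$(1+e^{-\eta})^{-1}$ take values in $[\frac12,1]$, so
\begin{equation}\label{comp}
\|\sigma\|_+^2-\cI(\sigma)\asymp\cW(\sigma),\qquad
\|\sigma\|_-^2\asymp\cW(\sigma).
\end{equation}
If $\int\sigma=0$, then $|\hat\sigma(\eta)|\le|\eta|\,\|t\sigma\|_{L^1}$, and
therefore
\begin{equation}\label{low}
\cI(\sigma)+\|(1-\Pi)^{-1}\sigma\|_{L^2}^2
\le C\big(\|\sigma\|_{L^2}^2+\|t\sigma\|_{L^1}^2\big).
\end{equation}
For a polynomial $Y(x)$ let $\cQ_\infty(Y)$ be the supremum of
$|\int\sigma\overline Y|^2/\cI(\sigma)$ over $\sigma\in L^2$ with zero mean and
compact support in $(-1,1)$. It is finite, because $Y$ may be replaced by a
smooth function of compact support. It is a Hermitian form which vanishes only
on constants.

\begin{proposition}\label{forms}
Let $Y$ be a fixed polynomial and $q(t)=Y(t/\ell)$. Then, as $n\to\infty$,
\begin{align}
\cQ_-(q)&=O(\ell),&\partial_u\cQ_-(q)&=O(1),\\
\cQ_+(q)&\to\cQ_\infty(Y),&
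\ell\,\partial_u\cQ_+(q)&\to-\tau\re\cQ_\infty(Y,xY').
\end{align}
\end{proposition}

\begin{proof}
We first treat the forms and then their derivatives. By (\ref{comp}) and
(\ref{wall}), $\cQ_-(q)\le C\int|q|^2(1+w)^{-1}dt=O(\ell)$.

For $\cQ_+$ we may assume that $Y$ is not constant. If $\sigma_0$ is allowed in
the definition of $\cQ_\infty$, then $\sigma(t)=\ell^{-1}\sigma_0(t/\ell)$ has
$\cW(\sigma)=O(1/\ell)$. Hence $\liminf\cQ_+(q)\ge\cQ_\infty(Y)>0$.

Conversely, let $\|\sigma\|_+=1$. Let $\sigma_1$ be the restriction of $\sigma$
to $|t|>(1+\delta)\ell$, corrected by a constant on $[0,1]$ so that its mean is
zero. By (\ref{wall}) and the Cauchy-Schwarz inequality, its $L^2$ norm is
$O(n^{-\delta/2})$ and its absolute moment of order $j$ is
$O(\ell^jn^{-\delta/2})$. Thus $\int\sigma_1\bar q\to0$, and
$\cI(\sigma_1)\to0$ by (\ref{low}). Rescaling $\sigma-\sigma_1$ by
$(1+2\delta)\ell$, we obtain uniformly in $\sigma$
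\[
\Big|\int\sigma\bar q\,dt\Big|^2\le
\cQ_\infty\big(Y((1+2\delta)\,\cdot)\big)\,\cI(\sigma)+o(1),\qquad
\cI(\sigma)\le1 .
\]
Since $\delta$ is arbitrary, $\cQ_+(q)\to\cQ_\infty(Y)$. Moreover, for the
maximizer the ratio $\cI(\sigma)/\|\sigma\|_+^2$ must tend to $1$. By
(\ref{comp}),
\begin{equation}\label{small}
\cW(\sigma)\to0\qquad\text{for the maximizer of }\cQ_+(q).
\end{equation}

From now on $\sigma$ is the maximizer in (\ref{dual}), for either sign. For
fixed $n$ the ratio $\partial_uw/w$ is bounded, locally uniformly in $u$, and
first order perturbation theory gives
\begin{equation}\label{pert}
\partial_u\cQ_\pm(q)=-\int\partial_uw\,|\sigma|^2dt .
\end{equation}
This integral is concentrated at the walls, in the sense that
\begin{equation}\label{conc}
\int_{||t|-\ell|>\delta\ell}(\ell+|t|)\,\partial_uw\,|\sigma|^2dt\to0 .
\end{equation}
Indeed, $\cW(\sigma)=O(\ell)$, so the part $|t|<(1-\delta)\ell$ is negligible
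by (\ref{wall}). Next, $\|t\sigma\|_{L^1}^2\le C\ell^3\cW(\sigma)$, and
$\|\phi\|_{L^2}=O(\ell^2)$ follows from (\ref{low}) for the upper sign and from
$\|\phi\|_{L^2}\le\|\sigma\|_{L^2}$ for the lower one. Integration of
(\ref{EL}) over $[0,1]$ gives $c_0=O(\ell^2)$. Now substitute
$\sigma=(q-c_0-\phi)/w$ in the part $|t|>(1+\delta)\ell$. By (\ref{wall}) this
part is $O(\ell^Cn^{-\delta})$, which proves (\ref{conc}). From
(\ref{transp}), (\ref{pert}) and (\ref{conc}) we conclude that
\begin{equation}\label{der}
-\ell\,\partial_u\cQ_\pm(q)
=\frac\tau2\,\big(1+o(1)\big)\int tw'|\sigma|^2dt+o(1).
\end{equation}

The last integral is found by a dilation. On the function $s^{-1}\sigma(t/s)$
the expression maximized in (\ref{dual}) takes the value
\[
2\re\int\sigma(t)\,\overline{q(st)}\,dt-\frac1s\int w(st)|\sigma|^2dt
-\frac1{2\pi}\int\frac{|\hat\sigma|^2\,d\eta}{s(1\mp e^{-|\eta|/s})} .
\]
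It is differentiable near $s=1$, because $\sigma=(q-c_0-\phi)/w$, and it has a
maximum at $s=1$. The $s$-derivative of the multiplier in the last term is a
bounded function of $\eta$. Therefore
\begin{equation}\label{virial}
\int tw'|\sigma|^2dt=2\re\cQ_\pm(q,tq')+O\big(\cW(\sigma)\big).
\end{equation}
For the lower sign the right-hand side is $O(\ell)$. For the upper sign it
tends to $2\re\cQ_\infty(Y,xY')$, by (\ref{small}) and polarization.
Substitution in (\ref{der}) completes the proof.
\end{proof}

Now we are ready to prove (\ref{main}).

\begin{proposition}\label{final}
For the network with the disorder (\ref{law}), for every $0<u<1$ and every
fixed $r\ge1$,
\[
\lim_{n\to\infty}\,(n\log n)\,\gamma_{n-r}=\pi r\tan\frac{\pi u}2 .
\]
\end{proposition}

\begin{proof}
Proposition \ref{forms} deals with Hermitian forms, so it holds uniformly on
bounded sets of polynomials of bounded degree. Apply Proposition \ref{second}
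to $q(v)=Y(v/\ell)$, where $Y$ is real and either even or odd. As a polynomial
in $x=t/\ell$, the function $q_+$ tends to $Y(ix)$, while $q_-$ has
coefficients $O(1/\ell)$. Hence $\cQ_-(q_-)$ and
$\ell\,\partial_u\cQ_-(q_-)$ tend to zero.

Let $\widetilde{\sf G}$ be the matrix with the entries
$\ell^{-i-j}({\sf G}_r)_{ij}$. By polarization within each parity,
\[
\widetilde{\sf G}_{ij}\to{\sf G}^\infty_{ij},\qquad
\ell\,\partial_u\widetilde{\sf G}_{ij}\to
-\frac\tau2\,(i+j)\,{\sf G}^\infty_{ij}.
\]
The matrix ${\sf G}^\infty$ is positive definite, since $\cQ_\infty$ vanishes
only on constants. The scale $\ell$ does not depend on $u$, so
\[
\ell\,\partial_u\log\det{\sf G}_r
=\ell\,{\rm tr}\big(\widetilde{\sf G}^{-1}\partial_u\widetilde{\sf G}\big)
\to-\tau\,(1+2+\dots+r).
\]
By (\ref{gram}) we get $\ell\,\partial_u\log h_{n-1-r}\to\tau r$. It remains to
use (\ref{exact}) and $\ell=\frac1\pi\log n$.
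\end{proof}

\begin{remark}
It is customary to estimate the Landauer conductance of a cylinder of length
$m$ by $\sum_{k=1}^{2n}\cosh^{-2}(m\gamma_k)$. For the equidistant spectrum
(\ref{main}) at $u=\frac12$ this gives Ohm's law with the conductivity
$\frac2\pi\log n$. This conversion is heuristic and is not a part of
Proposition \ref{final}.
\end{remark}

\begin{remark}
In the spinor representation $\Omega_j(\theta)$ is the product of a unitary
gate and a weak measurement on two neighbouring Majorana fermions. Our network
is then a circuit with independent, or forced, measurement outcomes
\cite{JBKL}, \cite{Fava}. Its Lyapunov exponents are
$\frac12\sum_{k\le n}\pm\gamma_k$, and the gap within a sector of fixed parity
is $\gamma_{n-1}$. Thus the purification time, defined as the inverse gap, is
asymptotic to $n\log n/(\pi\tau)$.
\end{remark}

\appendix

\section{The Parseval formula for pairs of symmetric matrices}

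Here we prove Proposition \ref{pars}. The letter $C$ denotes positive constants
determined by the normalization of the Haar measures.

Let $B\subset G$ be the lower triangular subgroup, let
$\varrho(\beta)=\prod_a|\beta_{aa}|^{2a-k-1}$, and let $H=O(k,\C)$. The set
$BH$ is open and of full measure, and $B\cap H=\{\pm1\}^k$. The Haar measure of
$G$ is proportional to $d_l\beta\,dh$ for $g=\beta h$, and to $d_l\beta\,dU$
for $g=\beta U$, $U\in U(k)$. If $F(\beta g)=\varrho(\beta)^2F(g)$, then
\begin{equation}\label{flag}
\int_{U(k)}F(U)\,dU=C\int_HF(h)\,dh ,
\end{equation}
and this integral is invariant under right translations of $F$. We extend
$\varrho$ to $G$ by $\varrho(\beta U)=\varrho(\beta)$ and write
$e^g_\bv(P)=e_\bv(gPg^T)$.

\medskip
\noindent{\em Integrability.}
The kernel of the operator $Q_0^k$ from (\ref{Qop}) is symmetric and lower
semicontinuous. For a fixed first argument it is positive on a non-empty
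Zariski open set. Hence the kernel of $Q_0^{2k}$ is lower semicontinuous and
everywhere positive. Since $(Q_0^{2k}e_0)(1)<\infty$ by (\ref{oned}), the
function $e_0=|e_\bv|$ is locally integrable on $\cS$. By Fubini's theorem and
(\ref{flag}),
\[
\int_{U(k)}e_0^U(gg^T)\,dU=C\int_H\varrho(hg^{-1})\,dh
\]
is finite for some $g$. The ratio $\varrho(h)/\varrho(hg^{-1})$ is bounded, so
\begin{equation}\label{temp}
\int_H\varrho(h)\,dh<\infty .
\end{equation}

\medskip
\noindent{\em The inversion formula on $\cS$.}
For $f\in C_c^\infty(G)$ and ${\bf z}\in\Sigma^k$ put
\[
f_{\bf z}(g_1,g_2)=\int_Bf(g_1^{-1}\beta g_2)\,\varrho(\beta)
\prod_a\chi_{z_a}(\beta_{aa})\,d_l\beta .
\]
This is the kernel of $f$ in the unitary principal series. On $U(k)^2$ it is
the Fourier transform of a smooth compactly supported function on the diagonal
torus. Hence for every $N$
\begin{equation}\label{decay}
|f_{\bf z}(g_1,g_2)|\le C_{f,N}\,(1+|{\bf z}|)^{-N}\varrho(g_1)\varrho(g_2).
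\end{equation}
The Plancherel formula for $GL(k,\C)$ \cite{GN}, \cite{HC} states that
\begin{equation}\label{GNf}
f(g)=C\int_{\Sigma^k}|\Delta({\bf z})|^2d{\bf z}
\int_{U(k)}f_{\bf z}(Ug^{-1},U)\,dU .
\end{equation}

Any $\varphi\in C_c^\infty(\cS)$ can be written as
$\varphi(gg^T)=\int_Hf(gh)\,dh$. We integrate (\ref{GNf}) over $g\in H$ and
apply (\ref{flag}):
\[
\varphi(1)=C\int_{\Sigma^k}|\Delta({\bf z})|^2d{\bf z}
\int_{H\times H}f_{\bf z}(h_1,h_2)\,dh_1dh_2 .
\]
The integral converges absolutely by (\ref{temp}) and (\ref{decay}). Since $H$
contains $\{\pm1\}^k$, only ${\bf z}=2\bv$ with $\bv\in\Sigma^k$ contribute.
For these values
\[
\int_Hf_{2\bv}(g,h)\,dh=C\int_\cS\varphi\,e^g_\bv\,d^*P .
\]
We insert the factor $\overline{e^{h_1}_\bv(1)}=1$, apply (\ref{flag}) to the
integral over $h_1$, and change $\bv$ to $-\bv$. This gives
\begin{equation}\label{inv}
\varphi(P)=C\int_{\Sigma^k}|\Delta(\bv)|^2d\bv\int_{U(k)}
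\Big(\int_\cS\varphi\,\overline{e^U_\bv}\,d^*P'\Big)\,e^U_\bv(P)\,dU
\end{equation}
for $P=1$, and by translation for all $P$. The expression in the parentheses
decreases rapidly in $\bv$, uniformly in $U$.

\medskip
\noindent{\em Passage to the quotient.}
Let $\Psi$ be a smooth invariant function on $\cX$ with compact support modulo
$G$. Choose $A\in C_c^\infty(\cX)$ with
$\int_GA(g\,\cdot)\,dg=\overline\Psi$. Then
$\int_{\cX/G}\overline\Psi\Phi=\iint A\Phi\,d^*Pd^*P'$. We expand
$A(P,\cdot)$ by (\ref{inv}) and integrate it against $\Phi(P,\cdot)$ by means
of (\ref{eig}):
\[
\int_{\cX/G}\overline\Psi\Phi
=C\int|\Delta(\bv)|^2\,\widehat\Phi(\bv)\,d\bv\iint A(P,P')
\int_{U(k)}e^U_\bv(P)\,\overline{e^U_\bv(P')}\,dU\,d^*Pd^*P' .
\]
The changes of the order of integration are justified by the rapid decrease in
$\bv$, the admissibility of $\Phi$ and the local integrability of $e_0$.

The integral over $U$ is a $G$-invariant function of $(P,P')$. By
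(\ref{flag}), at $P=1$ it equals $C\int_H\overline{e^h_\bv(P')}\,dh$. Write
$P=gg^T$ with $g\in G/H$ and combine the integrations over $G/H$ and $H$. The
inner triple integral becomes
$C\int\overline{\Psi(1,P')e_\bv(P')}\,d^*P'$. The same calculation with $|A|$
and $\bv=0$ shows that $\Psi$ is admissible. We have proved
\begin{equation}\label{polar}
\int_{\cX/G}\overline\Psi\,\Phi
=C\int_{\Sigma^k}\overline{\widehat\Psi}\;\widehat\Phi\;|\Delta|^2\,d\bv .
\end{equation}

For $\Phi=\Psi$ this is Proposition \ref{pars} for test functions. For a
general $\Phi$ with $\widehat\Phi\Delta\in L^2$, formula (\ref{polar}) and the
Cauchy-Schwarz inequality then show that $\Phi\in L^2(\cX/G)$. The integral in
the definition of admissibility is the $L^1$ norm for a locally finite measure
on $\cX/G$. So we can approximate $\Phi$ by test functions $\Psi_j$ in this
norm and in $L^2$ at the same time. Then $\widehat\Psi_j\Delta$ converges to
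$\widehat\Phi\Delta$ pointwise and is a Cauchy sequence in $L^2(\Sigma^k)$.
Passing to the limit, we obtain Proposition \ref{pars}. \qed

\begin{thebibliography}{99}

\bibitem{AALR} E.~Abrahams, P.W.~Anderson, D.C.~Licciardello,
T.V.~Ramakrishnan, Phys. Rev. Lett. {\bf 42} (1979) 673.

\bibitem{HLN} S.~Hikami, A.I.~Larkin, Y.~Nagaoka,
Prog. Theor. Phys. {\bf 63} (1980) 707.

\bibitem{SF} T.~Senthil, M.P.A.~Fisher, Phys. Rev. B {\bf 61} (2000) 9690.

\bibitem{EM} F.~Evers, A.D.~Mirlin, Rev. Mod. Phys. {\bf 80} (2008) 1355.

\bibitem{Ful} I.C.~Fulga, A.R.~Akhmerov, J.~Tworzyd{\l}o, B.~B\'eri,
C.W.J.~Beenakker, Phys. Rev. B {\bf 86} (2012) 054505.

\bibitem{JBKL} C.-M.~Jian, B.~Bauer, A.~Keselman, A.W.W.~Ludwig,
Phys. Rev. B {\bf 106} (2022) 134206.

\bibitem{Fava} M.~Fava, L.~Piroli, T.~Swann, D.~Bernard, A.~Nahum,
Phys. Rev. X {\bf 13} (2023) 041045.

\bibitem{MK} A.~MacKinnon, B.~Kramer, Phys. Rev. Lett. {\bf 47} (1981) 1546.

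\bibitem{PS} J.-L.~Pichard, G.~Sarma, J. Phys. C {\bf 14} (1981) L127.

\bibitem{GKS} F.~Germinet, A.~Klein, J.H.~Schenker,
Ann. of Math. {\bf 166} (2007) 215.

\bibitem{CC} J.T.~Chalker, P.D.~Coddington, J. Phys. C {\bf 21} (1988) 2665.

\bibitem{ABJ} J.~Asch, O.~Bourget, A.~Joye,
Ann. Henri Poincar\'e {\bf 11} (2010) 1341.

\bibitem{New} C.M.~Newman, Commun. Math. Phys. {\bf 103} (1986) 121.

\bibitem{LSS} A.W.W.~Ludwig, H.~Schulz-Baldes, M.~Stolz,
J. Stat. Phys. {\bf 152} (2013) 275.

\bibitem{IKK} A.P.~Isaev, D.~Karakhanyan, R.~Kirschner,
{\it Yang-Baxter $R$-operators for $osp$ superalgebras},
Nucl. Phys. B {\bf 965} (2021) 115355.

\bibitem{FTT} V.O.~Tarasov, L.A.~Takhtajan, L.D.~Faddeev,
Theor. Math. Phys. {\bf 57} (1983) 1059.

\bibitem{KaKi} D.~Karakhanyan, R.~Kirschner,
Nucl. Phys. B {\bf 951} (2020) 114905.

\bibitem{BHLY} T.~Bargheer, Y.-t.~Huang, F.~Loebbert, M.~Yamazaki,
{\it Integrable amplitude deformations for ${\cal N}=4$ super Yang-Mills and
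ABJM theory}, arXiv:1407.4449.

\bibitem{DKM} S.E.~Derkachov, G.P.~Korchemsky, A.N.~Manashov,
Nucl. Phys. B {\bf 617} (2001) 375.

\bibitem{DVP} M.~Duits, R.~Van Peski,
{\it The Gamma-disordered Aztec diamond}, arXiv:2512.03033.

\bibitem{BCY} G.~Barraquand, I.~Corwin, Z.~Yang,
{\it Stationary measures for integrable polymers on a strip},
arXiv:2306.05983.

\bibitem{DZ} P.~Deift, X.~Zhou, Ann. of Math. {\bf 137} (1993) 295.

\bibitem{SV} Y.~Sakellaridis, A.~Venkatesh,
{\it Periods and harmonic analysis on spherical varieties},
Ast\'erisque {\bf 396} (2017).

\bibitem{Os} V.I.~Oseledets, Trans. Moscow Math. Soc. {\bf 19} (1968) 197.

\bibitem{GN} I.M.~Gelfand, M.A.~Naimark,
{\it Unitary representations of the classical groups},
Trudy Mat. Inst. Steklov {\bf 36} (1950).

\bibitem{HC} Harish-Chandra, Trans. Amer. Math. Soc. {\bf 76} (1954) 485.

\end{thebibliography}

\end{document}
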